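\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Db}{\mathsf{D}^{\mathrm{b}}}
\newcommand{\tD}{\mathrm{D}}
\newcommand{\tH}{\mathrm{H}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\perf}{\operatorname{\mathsf{perf}}}
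\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\El}{El}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\coh}{coh}

\title[Gabriel, Kac and Auslander--Reiten]
{Gabriel's theorem, Kac's reflections and the existence of universal Auslander--Reiten triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the classes of indecomposable objects in the Grothendieck group of a smooth and proper dg-algebra over an algebraically closed field. We assume no $t$-structure, no exceptional sequence and no bound on cohomological degrees.

We prove a version of Gabriel's theorem: either the dg-algebra is derived equivalent to a product of Dynkin path algebras, or there is a class all of whose positive multiples are classes of indecomposable objects. We also prove that the Weyl group symmetry in Kac's theorem does not depend on heredity. The number of indecomposable objects of a given class is invariant under the reflection in any exceptional object, and under the partial Coxeter transformation of any admissible subcategory.

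As an application, we solve the existence problem for Minamoto's universal Auslander--Reiten triangle in positive characteristic: it exists precisely in Dynkin type. In characteristic zero, a smooth projective variety has one precisely when its dimension is at most one.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Classes of indecomposable objects}

Two theorems govern the dimension vectors of indecomposable representations of a quiver. Gabriel's theorem \cite{Gabriel} singles out the Dynkin quivers. Kac's theorem \cite{Kac} identifies these vectors with the positive roots of a root system, and its main step is that the number of indecomposables is invariant under the Weyl group. Both theorems concern hereditary categories. We show that versions of both hold for the perfect derived category $\perf A$ of every smooth and proper dg-algebra $A$ over an algebraically closed field $\kk$.

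Call an element of the Grothendieck group $K_0(A)$ a \emph{root} if it is the class of an indecomposable object. Call $\delta\in K_0(A)$ \emph{imaginary} if $n\delta$ is a root for every $n\geq 1$. Outside the hereditary case zero may be a root, and it is then imaginary.

\begin{theorem}[Theorem \ref{thm:gabriel}]\label{intro:gabriel}
For a smooth and proper dg-algebra $A$, exactly one of the following holds.
\begin{enumerate}[(1)]
\item $\perf A\simeq \Db(\md \kk Q)$, where $Q$ is a disjoint union of Dynkin quivers.
\item $K_0(A)$ contains an imaginary root.
\end{enumerate}
\end{theorem}

In the first case we say that $A$ is \emph{of Dynkin type}. Thus a condition on $K_0$ alone, for instance that no root is divisible by $2$, forces $\perf A$ to have a tilting object and only finitely many indecomposables up to shift.

Let $m(\alpha)\in\NN\cup\{\infty\}$ be the number of indecomposable objects of class $\alpha$, counted up to isomorphism and even shift. Write $\chi$ for the Euler form.

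\begin{theorem}[Theorem \ref{thm:kac}, Corollary \ref{cor:reflection}]\label{intro:kac}
Let $E\in\perf A$ be an exceptional object, and put
\[
s_E(\alpha):=\alpha-\bigl(\chi([E],\alpha)+\chi(\alpha,[E])\bigr)[E].
\]
Then $m(s_E(\alpha))=m(\alpha)$ for all $\alpha\in K_0(A)$. More generally, $m$ is invariant under the partial Coxeter transformation $\Phi_{\cB}$ of every admissible subcategory $\cB$ (Definition \ref{def:coxeter}).
\end{theorem}

The reflection $s_E$ usually does not preserve $\chi$, so this symmetry is not induced by an autoequivalence. We prove a finer statement, in which the components of an object along $\cB$ are prescribed. It holds for triangulated categories with no dg-enhancement.

\subsection{Universal Auslander--Reiten triangles}

Let $A^{\vee}$ be the bimodule dual of $A$. A \emph{universal Auslander--Reiten (AR) triangle} is an exact triangle of dg-bimodules
\[
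A\longrightarrow \Xi\longrightarrow A^{\vee}[1]\longrightarrow A[1]
\]
whose derived tensor product with each indecomposable perfect module is an AR-triangle. Herschend and Minamoto \cite{HM} found such triangles for path algebras. Minamoto \cite{Minamoto} constructed one for each non-positive smooth and proper dg-algebra with a \emph{regular weight}, that is, a homomorphism $K_0(A)\to\kk$ vanishing on no root. This leaves the question of which dg-algebras have one. Theorem \ref{intro:gabriel} answers it in positive characteristic, with no non-positivity assumption.

\begin{theorem}[Theorem \ref{thm:charp}]\label{intro:charp}
Suppose that $\kk$ has positive characteristic. A smooth and proper dg-algebra has a universal AR-triangle if and only if it is of Dynkin type.
\end{theorem}

In characteristic zero we do not obtain a classification of all smooth and proper dg-algebras with a universal AR-triangle. We settle the geometric case: a smooth projective variety has one if and only if it is a point or a curve (Proposition \ref{prop:varieties}). In every characteristic, Theorem \ref{intro:kac} gives an action of the reflections $s_E$ on the regular weights. It supplements the action of the derived Picard group studied in \cite{Minamoto}.

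\subsection{Related work and perspective}

Earlier characterizations of Dynkin type assume that there are finitely many indecomposables up to shift \cite{CYZ,Hanihara} (see also \cite{Amiot,XZ}), or that the indecomposable complexes over a finite-dimensional algebra have bounded size \cite{ZH}. We use Hanihara's theorem in our proof. The new difficulty is to find any exceptional object in an abstract smooth and proper category. We do so by considering objects of least total cohomology, together with a chain argument modelled on the proofs of the first Brauer--Thrall conjecture \cite{Roiter,Auslander}. Indecomposable dg-modules were constructed by iterated cones in \cite{Schmidt}. Our final induction adapts the classical treatment of one-point extensions by representations of posets \cite{Ringel}.

Crawley-Boevey \cite{CB} proved Weyl group symmetry for weighted projective lines by means of Hall Lie algebras of root categories. Our proof is closer to that of Kac, who combined the reflection functors of \cite{BGP} with a count over finite fields showing that the orientation of an arrow is irrelevant. The counting argument in Proposition \ref{prop:dual} is his (see also \cite{KR}). What we add is that it can be applied to the whole gluing bimodule of a semiorthogonal decomposition, which is dualized by mutation in the sense of Bondal and Kapranov \cite{BK}.

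By Lemma \ref{lem:weight}, the main obstacle to a classification in characteristic zero is to determine all smooth and proper dg-algebras for which zero is not a root. Proposition \ref{prop:stone} applies to all of them.

\subsection{Organization of the paper}

Section \ref{sec:bimodules} treats bimodule problems and their relation to semiorthogonal decompositions. Theorem \ref{intro:kac} is proved in Section \ref{sec:kac}. Theorem \ref{intro:gabriel} is proved in Section \ref{sec:gabriel}, which does not depend on Section \ref{sec:kac}. Section \ref{sec:AR} contains the applications to universal AR-triangles. Appendix \ref{sec:appendix} states the two classification theorems that we quote.

\subsection{Notations and conventions}

The field $\kk$ is algebraically closed, categories and functors are $\kk$-linear, and $\tD$ is the $\kk$-dual. In a triangulated category we put $\Hom^i(X,Y):=\Hom(X,Y[i])$. We write $\Hom^*$, $\Hom^{\ev}$ and $\Hom^{\odd}$ for the direct sums over all, even and odd $i$.

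The letter $\cT$ denotes an essentially small, idempotent complete triangulated category in which every space $\Hom^*(X,Y)$ is finite-dimensional. It is Krull--Schmidt, and no non-zero object of it is isomorphic to a non-trivial shift of itself. The category $\perf A$ is an example whenever $A$ is proper.

An object $E$ is \emph{exceptional} if $\Hom^*(E,E)=\kk$. A sequence $(E_1,\dots,E_r)$ of such objects is \emph{exceptional} if $\Hom^*(E_j,E_i)=0$ for $i<j$. A thick subcategory is \emph{admissible} if its inclusion has both adjoints. The triangulated subcategory $\langle E_1,\dots,E_r\rangle$ generated by an exceptional sequence is thick and admissible \cite{Bondal}. We do not distinguish between infinite cardinals.

\section{Bimodule problems and semiorthogonal decompositions}\label{sec:bimodules}

\subsection{A bimodule and its dual}

Let $\cA,\cB$ be $\Hom$-finite Krull--Schmidt categories, and let $M:\cA^{\mathrm{op}}\times\cB\to\md\kk$ be a bilinear functor. The category $\El(M)$ has as objects the triples $(a,b,x)$ with $x\in M(a,b)$. A morphism $(a,b,x)\to(a',b',x')$ is a pair $f:a\to a'$, $g:b\to b'$ with $gx=x'f$. This category is again $\Hom$-finite and Krull--Schmidt.

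Let $n_M(a,b)\in\NN\cup\{\infty\}$ be the number of isomorphism classes of indecomposable triples $(a,b,x)$ with $a$ and $b$ given. The dual bimodule $\tD M:\cB^{\mathrm{op}}\times\cA\to\md\kk$ is defined by $(\tD M)(b,a):=\tD(M(a,b))$.

\begin{proposition}\label{prop:dual}
We have $n_M(a,b)=n_{\tD M}(b,a)$ for all $a\in\cA$ and $b\in\cB$.
\end{proposition}

\begin{proof}
We may assume that $\cA$ and $\cB$ have finitely many indecomposables $a_1,\dots,a_r$ and $b_1,\dots,b_s$. A pair $(a,b)$ is then determined by its vector of multiplicities $d\in\NN^{r+s}$. The isomorphism classes of triples with vector $d$ are the orbits of $G_d=\Aut(a)\times\Aut(b)$ on $V_d=M(a,b)$. For $\tD M$ they are the orbits of $G_d$ on the contragredient representation $\tD V_d$.

We first reduce to the algebraic closure of a finite field. Choose bases of the spaces $\Hom(a_i,a_j)$ and $\Hom(b_i,b_j)$ consisting of identities and radical morphisms, and choose bases of the spaces $M(a_i,b_j)$. The structure constants generate a finitely generated subring $R\subset\kk$. A homomorphism from $R$ to an algebraically closed field $K$ gives categories and a bimodule over $K$. The radical basis elements still span a nilpotent ideal, so the $a_i$ and the $b_j$ remain indecomposable and pairwise non-isomorphic.

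A non-zero triple is indecomposable if and only if it has no idempotent endomorphism other than $0$ and $1$. Hence, for fixed $d$ and $N$, the existence of $N$ pairwise non-isomorphic indecomposable triples over $K$ with vector $d$ is a first-order condition on the structure constants. By Chevalley's theorem it defines a constructible subset of $\operatorname{Spec}R$. The same is true for $\tD M$. If the proposition fails, then for some $N$ the generic point lies in exactly one of these two subsets, and so does some closed point. We may therefore assume that $\kk=\overline{\FF}_q$ and that the structure constants lie in $\FF_q$.

The Frobenius $F$ of $\FF_q$ now permutes the isomorphism classes of triples, preserving direct sums and the vector $d$. Let $o(d,e)$ be the number of classes with vector $d$ fixed by $F^e$, and let $\iota(d,e)$ be the number of indecomposable ones among them. The group $G_d$ and all its stabilizers are unit groups of finite-dimensional algebras, hence connected. By Lang's theorem, $o(d,e)$ is the number of orbits of $G_d(\FF_{q^e})$ on $V_d(\FF_{q^e})$. An invertible matrix and its inverse transpose have fixed spaces of the same dimension. By Burnside's formula, the numbers $o(d,e)$ are therefore the same for $M$ and for $\tD M$.

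By the Krull--Schmidt theorem,
\[
\sum_d o(d,e)\,t^d=\prod_{\omega}\bigl(1-t^{|\omega|\,d(\omega)}\bigr)^{-1},
\]
where $\omega$ runs over the $F^e$-orbits of indecomposable classes, and $d(\omega)$ is the vector of any member of $\omega$. The coefficient of $t^d$ in the logarithm of the right-hand side is
\[
\sum_{l\mid d}\frac1l\,\iota(d/l,el).
\]
By induction on $d$, the numbers $\iota(d,e)$ are the same for $M$ and for $\tD M$. Every class is fixed by a power of $F$, so both numbers in the proposition equal $\sup_e\iota(d,e)$.
\end{proof}

\subsection{Gluing}

The following standard lemma translates a semiorthogonal decomposition into a bimodule problem.

\begin{lemma}\label{lem:gluing}
Let $\cA,\cB\subset\cT$ be thick subcategories with $\Hom(\cB,\cA)=0$, and put $M(a,b):=\Hom(a,b[1])$. To a triple $(a,b,x)$ attach the object $Y$ in an exact triangle
\begin{equation}\label{eq:gluing}
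b\longrightarrow Y\longrightarrow a\xrightarrow{\ x\ }b[1].
\end{equation}
Two triples are isomorphic if and only if the attached objects are isomorphic. A triple is indecomposable if and only if the attached object is indecomposable.
\end{lemma}

\begin{proof}
Let $Y'$ be attached to $(a',b',x')$. Since $\Hom^*(b,a')=0$, each morphism $u:Y\to Y'$ extends uniquely to a morphism $(g,u,f)$ of the triangles \eqref{eq:gluing}. The assignment $u\mapsto(f,g)$ is linear and respects composition. Every morphism of triples arises in this way by the axiom (TR3), and $u$ is invertible if and only if $(f,g)$ is. This proves the first claim. It also shows that $\End(Y)\to\End(a,b,x)$ is surjective with kernel contained in the radical. So one of these algebras is local if and only if the other is.
\end{proof}

\section{Kac's reflections}\label{sec:kac}

\subsection{Partial Coxeter transformations}

Let $\cB\subset\cT$ be an admissible subcategory, and let $i^*$ and $i^!$ be the left and right adjoints of its inclusion. Assume that $\cB$ has a Serre functor $\mathsf S_{\cB}$, and put $\tau_{\cB}:=\mathsf S_{\cB}[-1]$. This assumption is automatic if $\cT$ has a Serre functor \cite{BK}, in particular if $\cT=\perf A$ with $A$ smooth and proper.

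\begin{definition}\label{def:coxeter}
The \emph{partial Coxeter transformation} of $\cB$ is the endomorphism of $K_0(\cT)$ given by
\[
\Phi_{\cB}[Y]:=[Y]-[i^!Y]-[\mathsf S_{\cB}\,i^*Y].
\]
\end{definition}

For $\cB=\cT$ this is the usual Coxeter transformation $[Y]\mapsto[\tau_{\cT}Y]$.

Put ${}^{\perp}\cB:=\{c\mid\Hom(c,\cB)=0\}$ and $\cB^{\perp}:=\{a\mid\Hom(\cB,a)=0\}$. Each $Y\in\cT$ lies in exact triangles
\[
c\to Y\to b\to c[1],\qquad b'\to Y\to a\to b'[1]
\]
with $b,b'\in\cB$, $c\in{}^{\perp}\cB$ and $a\in\cB^{\perp}$. These four objects are determined up to isomorphism by $Y$. Mutation is an exact equivalence $L:{}^{\perp}\cB\to\cB^{\perp}$, which comes with functorial exact triangles
\begin{equation}\label{eq:mutation}
i^!c\to c\to Lc\to i^!c[1];
\end{equation}
see \cite{Bondal,BK}. For $b\in\cB$ and $c\in{}^{\perp}\cB$ the definition gives
\begin{equation}\label{eq:classes}
\Phi_{\cB}([b]+[c])=[\tau_{\cB}b]+[Lc].
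\end{equation}
Since $K_0(\cT)=K_0(\cB)\oplus K_0({}^{\perp}\cB)=K_0(\cB)\oplus K_0(\cB^{\perp})$, the map $\Phi_{\cB}$ is an automorphism.

\subsection{The symmetry theorem}

As in the introduction, $m(\alpha)$ is the number of orbits of $[2]$ on the isomorphism classes of indecomposable objects of class $\alpha\in K_0(\cT)$.

\begin{theorem}\label{thm:kac}
In the above setting the following statements hold.
\begin{enumerate}[(1)]
\item Let $b\in\cB$ and $c\in{}^{\perp}\cB$. Up to isomorphism, there are as many indecomposable objects $Y$ lying in an exact triangle
\[
c\to Y\to b\to c[1]
\]
as there are indecomposable objects $Y'$ lying in an exact triangle
\[
\tau_{\cB}b\to Y'\to Lc\to \tau_{\cB}b[1].
\]
\item We have $m(\Phi_{\cB}(\alpha))=m(\alpha)$ for all $\alpha\in K_0(\cT)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Lemma \ref{lem:gluing}, the two numbers are $n_M(b,c)$ and $n_{M'}(c,b)$, where
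\[
M(b,c):=\Hom(b,c[1]),\qquad M'(c,b):=\Hom(Lc,\tau_{\cB}b[1]).
\]
Here we have used that $L$ and $\tau_{\cB}$ are equivalences. There are isomorphisms, natural in $b$ and $c$,
\[
\Hom(Lc,\mathsf S_{\cB}b)\cong\Hom(i^!c[1],\mathsf S_{\cB}b)
\cong\tD\Hom(b,i^!c[1])\cong\tD\Hom(b,c[1]).
\]
The first comes from \eqref{eq:mutation} and $\Hom^*(c,\cB)=0$. The second is Serre duality in $\cB$, and the third is adjunction. Thus $M'\cong\tD M$, and Proposition \ref{prop:dual} applies.

(2) The group generated by $[2]$ acts freely on the isomorphism classes of non-zero pairs $(b,c)$. Hence $m(\alpha)$ is the sum of the numbers $n_M(b,c)$ over representatives of the orbits of pairs with $[b]+[c]=\alpha$. The map $(b,c)\mapsto(\tau_{\cB}b,Lc)$ is a bijection onto the classes of pairs in $\cB\times\cB^{\perp}$, and it commutes with $[2]$. By \eqref{eq:classes}, $m(\Phi_{\cB}(\alpha))$ is the sum of the numbers $n_{M'}(c,b)$ over the same representatives. Now apply (1).
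\end{proof}

Let $W(\cT)$ be the group generated by the reflections $s_E$ in all exceptional objects $E$ of $\cT$.

\begin{corollary}\label{cor:reflection}
The function $m$ is invariant under $W(\cT)$. In particular, $W(\cT)$ permutes the roots, and it permutes the imaginary roots.
\end{corollary}

\begin{proof}
The Serre functor of $\cB=\langle E\rangle$ is the identity. We have $i^!Y=\Hom^*(E,Y)\otimes E$ and $i^*Y=\tD\Hom^*(Y,E)\otimes E$. Therefore $\Phi_{\cB}=s_E$.
\end{proof}

\begin{example}
Let $A=\kk Q/I$, where $Q$ is acyclic and $I$ is any admissible ideal. The simple modules $S_i$ are exceptional. So every vector obtained from some $[S_i]$ by applying reflections $s_{S_j}$ is the dimension vector of an indecomposable complex. One cannot replace complexes by modules. For the linear quiver with three vertices and a zero relation, $s_{S_1}[S_3]=[S_3]-[S_1]$.
\end{example}

\begin{example}
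Let $\cT$ be the bounded derived category of a weighted projective line. The line bundles are exceptional, and so are the simple sheaves at points of weight at least two. In the notation of \cite{CB}, each real root $\alpha+r\delta$ is conjugate under the corresponding reflections to $\alpha_*+r\delta=[\cO(r\vec c)]$. An indecomposable sheaf of rank one is a line bundle and is determined by its class. Thus $m=1$ on all real roots, which is the real root part of \cite[Theorem 1]{CB}.
\end{example}

\section{Gabriel's theorem}\label{sec:gabriel}

In this section $A$ is a smooth and proper dg-algebra. For a dg-$A$-module $X$ we write $\tH(X)$ for its total cohomology and put $h(X):=\dim\tH(X)$. If $X$ is perfect and non-zero, then $0<h(X)<\infty$.

\subsection{Objects of least cohomology}

\begin{lemma}\label{lem:chain}
Let $X_1\to X_2\to\cdots$ be a sequence of morphisms between indecomposable objects of $\perf A$. Assume that the numbers $h(X_n)$ are bounded and that $\varinjlim\tH(X_n)\neq0$. Then all but finitely many of the morphisms are invertible.
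\end{lemma}

\begin{proof}
Let $X$ be the homotopy colimit in the derived category of $A$, with its compatible morphisms $u_n:X_n\to X$. The space $\tH(X)=\varinjlim\tH(X_n)$ is non-zero and finite-dimensional. By smoothness, the bimodule $A$ lies in the thick subcategory generated by $A\otimes_{\kk}A$. Hence $X$ lies in the thick subcategory generated by the perfect module $A\otimes_{\kk}X$, and $X$ is compact.

It follows that $\Hom(X,X)=\varinjlim\Hom(X,X_n)$. So the identity of $X$ factors through $u_n$ for all large $n$. As $X\neq0$ and $X_n$ is indecomposable, these $u_n$ are invertible. The claim follows.
\end{proof}

\begin{proposition}\label{prop:stone}
Assume that zero is not a root. Then every non-zero thick subcategory $\cU$ of $\perf A$ contains an object $X$ with $\Hom^{\ev}(X,X)=\kk$.
\end{proposition}

\begin{proof}
Let $h_0$ be the least value of $h$ on the non-zero objects of $\cU$, and let $\cM$ be the class of objects of $\cU$ attaining it. These objects are indecomposable. Suppose that $\Hom^{\ev}(X,X)\neq\kk$ for every $X\in\cM$.

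Let $X\in\cM$. Since $\End(X)$ is local with residue field $\kk$, there is a non-zero non-invertible morphism $f:X[2j]\to X$ for some $j\in\ZZ$. Complete it to an exact triangle
\[
X[2j]\xrightarrow{\ f\ }X\xrightarrow{\ g\ }Z\longrightarrow X[2j+1].
\]
Then $Z\neq0$ and $[Z]=0$, so $Z$ is decomposable. Therefore
\[
2h_0\leq h(Z)=2h_0-2\rank\tH(f).
\]
We conclude that $\tH(g)$ is injective and that $Z=X'\oplus X''$ with $X',X''\in\cM$. Neither component of $g$ is invertible, since otherwise $g$ would be a split monomorphism and $f$ would vanish.

Thus, for every $X\in\cM$ and every non-zero $x\in\tH(X)$, there is a non-invertible morphism from $X$ to an object of $\cM$ which does not annihilate $x$. Iterating this, we obtain a sequence that contradicts Lemma \ref{lem:chain}.
\end{proof}

\subsection{Two sources of imaginary roots}

\begin{lemma}\label{lem:loop}
Let $X\in\perf A$ satisfy $\Hom^{\ev}(X,X)=\kk$. If $X$ is not exceptional, then $[X]$ is imaginary.
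\end{lemma}

\begin{proof}
Put $d:=\dim\Hom^{\odd}(X,X)\geq1$. We construct objects $Z_n$ for $n\geq1$ with the following properties.
\begin{enumerate}[(a)]
\item $Z_n$ is an iterated extension of $n$ even shifts of $X$.
\item $\Hom^{\ev}(X,Z_n)$ is one-dimensional and concentrated in degree $0$.
\end{enumerate}
Note that (a) implies the following.
\begin{equation}\label{eq:detect}
\text{Every non-zero direct summand $U$ of $Z_n$ has $\Hom^{\ev}(X,U)\neq0$.}
\end{equation}
Indeed, otherwise d\'evissage gives $\Hom(Z_n,U)=0$. So (a) and (b) show that $Z_n$ is indecomposable of class $n[X]$, as required.

Take $Z_1:=X$, and suppose that $Z_n$ has been constructed. Since $\chi(X,Z_n)=n(1-d)\leq0$, there is a non-zero morphism $g:X[-e_n]\to Z_n$ with $e_n$ odd. Define $Z_{n+1}$ by the exact triangle
\[
X[-e_n]\xrightarrow{\ g\ }Z_n\longrightarrow Z_{n+1}\longrightarrow X[1-e_n].
\]
It satisfies (a). The space $\Hom^{\ev}(X,X[1-e_n])$ is spanned by the identity of $X$, which the connecting map sends to $\pm g\neq0$. Hence $\Hom^{\ev}(X,Z_{n+1})$ is a quotient of $\Hom^{\ev}(X,Z_n)$. It remains to see that this quotient is non-zero.

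If $d\geq2$, then $\chi(X,Z_{n+1})\neq0$. So $Z_{n+1}\neq0$, and \eqref{eq:detect} applies.

If $d=1$, then $\Hom^*(X,X)$ has a basis in degrees $0$ and $e_1$. In this case we include in the induction the statement that $\Hom^*(X,Z_n)$ has a basis in degrees $0$ and $e_n=1+n(e_1-1)$. The space $\Hom^*(X,X[-e_n])$ has a basis in degrees $e_n$ and
\[
e_n+e_1=2+(n+1)(e_1-1).
\]
The last number is even, and it is non-zero because $e_1-1$ is even and $n+1\geq2$. So composition with $g$ maps the first basis element to $g$ and the second to zero. Therefore $\Hom^*(X,Z_{n+1})$ has a basis in degrees $0$ and $e_n+e_1-1=1+(n+1)(e_1-1)$. This completes the induction.
\end{proof}

\begin{lemma}\label{lem:kronecker}
Let $(E,F)$ be an exceptional sequence in $\perf A$ with $\dim\Hom^*(E,F)\geq2$. Then there is an imaginary root.
\end{lemma}

\begin{proof}
After shifting $F$, we can choose $x_1:E\to F[1]$ and $x_2:E\to F[e+1]$ that are linearly independent in $\Hom^*(E,F)$. Put
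\[
a:=\bigoplus_{i=0}^{n-1}E[ie],\qquad b:=\bigoplus_{i=0}^{n-1}F[ie].
\]
Let $x:a\to b[1]$ be the matrix with the shifts of $x_1$ on the diagonal and the shifts of $x_2$ just below it. An endomorphism of the triple $(a,b,x)$ is a pair of scalar $n\times n$ matrices. Comparing the coefficients of $x_1$ shows that the two matrices are equal. Comparing those of $x_2$ shows that they commute with a nilpotent Jordan block. So $\End(a,b,x)$ is a subalgebra of $\kk[t]/(t^n)$, and it is local.

By Lemma \ref{lem:gluing}, the class $\sum_{i=0}^{n-1}(-1)^{ie}([E]+[F])$ is a root. If $e$ is even, then $[E]+[F]$ is imaginary. If $e$ is odd, then the case $n=2$ shows that zero is a root.
\end{proof}

\subsection{The dichotomy}

\begin{proposition}\label{prop:induction}
Assume that there is no imaginary root. For every exceptional sequence $(E_1,\dots,E_r)$ in $\perf A$, the category $\cU=\langle E_1,\dots,E_r\rangle$ is equivalent to $\Db(\md\kk Q)$ for a disjoint union $Q$ of Dynkin quivers.
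\end{proposition}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. By Theorem \ref{thm:hanihara}, it suffices to show that $\cU$ has finitely many indecomposables up to shift.

Put $\cA:=\langle E_1,\dots,E_{r-1}\rangle$ and $E:=E_r$. By induction, $\cA$ has finitely many indecomposables up to shift, and all of them are exceptional. For each such object $Y$ the sequence $(Y,E)$ is exceptional, so Lemma \ref{lem:kronecker} gives
\begin{equation}\label{eq:thin}
\dim\Hom^*(Y,E)\leq1.
\end{equation}
Let $P$ be a set of representatives of the indecomposables $Y\in\cA$ with $\Hom(Y,E[1])\neq0$. It is finite. For $Y\in P$ choose a non-zero morphism $x_Y:Y\to E[1]$. Write $Y'\preceq Y$ if $x_Y$ factors through $x_{Y'}$. This relation is reflexive and transitive. It is antisymmetric, because an endomorphism $u$ of $Y$ with $x_Yu=x_Y$ is not nilpotent and hence is invertible.

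By Lemma \ref{lem:gluing}, the indecomposables of $\cU$ correspond to the indecomposable triples $(a,b,x)$ with $a\in\cA$ and $b\in\langle E\rangle$. Write $b=\bigoplus_j b_j$, where $b_j$ is a sum of copies of $E[j]$. Write $a=a'\oplus\bigoplus_j a_j$, where $\Hom^*(a',E)=0$ and $a_j$ is a sum of objects $Y[j]$ with $Y\in P$. By \eqref{eq:thin}, the only components of $x$ that can be non-zero are those of the form $a_j\to b_j[1]$. So an indecomposable triple either has $b=0$, or is a shift of one with
\[
a=\bigoplus_{Y\in P}Y^{\oplus d_Y},\qquad b=E^{\oplus d_0}.
\]

For such a triple, $x$ is a scalar matrix with $d_0$ rows and with a block of $d_Y$ columns for each $Y\in P$. The group $\Aut(b)$ acts by row operations. The algebra $\End(a)$ acts on the columns through the algebra of all block matrices whose $(Y',Y)$-block vanishes unless $Y'\preceq Y$. A surjection of finite-dimensional algebras is surjective on unit groups. Hence the isomorphism classes of these triples are the equivalence classes of matrix representations of the poset $P$, as recalled in Appendix \ref{sec:appendix}. This identification respects direct sums. A representation of dimension $d$ gives an object of class
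\[
\gamma(d):=d_0[E]+\sum_{Y\in P}d_Y[Y].
\]

If $P$ had infinitely many indecomposable representations, Theorem \ref{thm:kleiner} would provide a vector $\mu$ such that $\gamma(\mu)$ is imaginary. So $P$ has finitely many, and $\cU$ has finitely many indecomposables up to shift.
\end{proof}

\begin{theorem}\label{thm:gabriel}
Let $A$ be a smooth and proper dg-algebra, and let $\ell\geq2$ be an integer. The following conditions are equivalent.
\begin{enumerate}[(1)]
\item $A$ is of Dynkin type.
\item No root belongs to $\ell K_0(A)$.
\item There is no imaginary root.
\end{enumerate}
\end{theorem}

\begin{proof}
In Dynkin type every root $\alpha$ satisfies $\chi(\alpha,\alpha)=1$, so (1) implies (2). It is clear that (2) implies (3).

Assume (3). In particular zero is not a root. By Proposition \ref{prop:stone} and Lemma \ref{lem:loop}, every non-zero thick subcategory of $\perf A$ contains an exceptional object.

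By the Hirzebruch--Riemann--Roch theorem \cite{Shklyarov}, the Chern characters of an exceptional sequence have a unitriangular Gram matrix for the Mukai pairing. They are therefore linearly independent in the finite-dimensional space $\HH_0(A)$. So there is an exceptional sequence $(E_1,\dots,E_r)$ of maximal length. The thick subcategory ${}^{\perp}\langle E_1,\dots,E_r\rangle$ contains no exceptional object, and hence it is zero. Since $\langle E_1,\dots,E_r\rangle$ is admissible, it equals $\perf A$. Now (1) follows from Proposition \ref{prop:induction}.
\end{proof}

\section{Universal Auslander--Reiten triangles}\label{sec:AR}

\subsection{Preliminary}

Let $A$ be smooth and proper. The functor $A^{\vee}\otimes_A^{\mathbb L}-$ is inverse to the Serre functor. For $M\in\perf A$ we therefore have a non-degenerate pairing
\[
\langle-,-\rangle:\End(M)\times\Hom(A^{\vee}\otimes_A^{\mathbb L}M,M)\longrightarrow\kk.
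\]
We identify $\HH_0(A)$ with the space of morphisms $\theta:A^{\vee}\to A$ in the derived category of bimodules, and put $\theta_M:=\theta\otimes_A^{\mathbb L}M$. We recall three facts from \cite[Sections 3.2 and 3.4, Appendix A]{Minamoto}. None of them requires $A$ to be non-positive.
\begin{enumerate}[(i)]
\item (Happel's criterion \cite{Happel}.) For $M$ indecomposable, the exact triangle on $\theta_M$ rotates to an AR-triangle starting at $M$ if and only if $\langle\mathrm{id}_M,\theta_M\rangle\neq0$ and $\langle\rad\End(M),\theta_M\rangle=0$.
\item We have $\langle\mathrm{id}_M,\theta_M\rangle=\langle\ch[M],\theta\rangle_{\mathsf{Mukai}}$, where the Chern character $\ch:K_0(A)\to\HH_0(A)$ is additive.
\item For $N\in\perf A$ and $\theta=\ch[N]$, the number $\langle f,\theta_M\rangle$ is the supertrace of $f\in\End(M)$ on $\Hom^*(N,M)$.
\end{enumerate}

We call a homomorphism $v:K_0(A)\to\kk$ \emph{regular} if it vanishes on no root.

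\begin{lemma}\label{lem:weight}
\begin{enumerate}[(1)]
\item If $A$ has a universal AR-triangle, then there is a regular homomorphism $K_0(A)\to\kk$.
\item Let $N_i\in\perf A$ and $\lambda_i\in\kk$ be such that $v=\sum_i\lambda_i\chi(N_i,-)$ is regular. Then $\theta=\sum_i\lambda_i\ch[N_i]$ defines a universal AR-triangle.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\theta$ defines the triangle, then $\langle\ch(-),\theta\rangle_{\mathsf{Mukai}}$ is regular by (i) and (ii).

(2) This is the argument of \cite[Section 4.2]{Minamoto}. By (iii) we have $\langle\mathrm{id}_M,\theta_M\rangle=v[M]$, and $\langle f,\theta_M\rangle=0$ for nilpotent $f$. Now apply (i).
\end{proof}

\begin{corollary}
If $v$ is regular, then so is $v\circ\Phi_{\cB}$ for every admissible subcategory $\cB$ of $\perf A$. In particular, $W(\perf A)$ acts on the set of regular homomorphisms.
\end{corollary}

\begin{proof}
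By Theorem \ref{thm:kac}, the map $\Phi_{\cB}$ permutes the roots.
\end{proof}

For non-positive $A$, every homomorphism $K_0(A)\to\kk$ has the form required in Lemma \ref{lem:weight}(2); see \cite[Section 4.1]{Minamoto}. In that case the reflections permute the universal AR-triangles constructed in \cite{Minamoto}.

\subsection{Positive characteristic}

\begin{theorem}\label{thm:charp}
Suppose that $\kk$ has characteristic $p>0$. For a smooth and proper dg-algebra $A$, the following conditions are equivalent.
\begin{enumerate}[(1)]
\item $A$ has a universal AR-triangle.
\item There is a regular homomorphism $K_0(A)\to\kk$.
\item $A$ is of Dynkin type.
\end{enumerate}
\end{theorem}

\begin{proof}
Lemma \ref{lem:weight}(1) shows that (1) implies (2). A homomorphism to $\kk$ vanishes on $pK_0(A)$, so (2) implies (3) by Theorem \ref{thm:gabriel}.

Assume (3), and let $N_1,\dots,N_s$ be the indecomposables up to shift. For each $j$, the linear form $\lambda\mapsto\sum_i\lambda_i\chi(N_i,N_j)$ on $\kk^s$ is non-zero, because $\chi(N_j,N_j)=1$. Since $\kk$ is infinite, some $\lambda$ lies in none of their kernels. Lemma \ref{lem:weight}(2) now gives (1).
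\end{proof}

\subsection{Smooth projective varieties}

Let $X$ be a connected smooth projective variety. Then $\Db(\coh X)\simeq\perf A_X$ for a smooth and proper dg-algebra $A_X$ \cite{BV,TV}.

\begin{proposition}\label{prop:varieties}
Suppose that $\kk$ has characteristic zero. Then $A_X$ has a universal AR-triangle if and only if $\dim X\leq1$.
\end{proposition}

\begin{proof}
Let $x\in X$ be a closed point. If $\dim X\geq2$, there is a non-zero morphism $f:\cO_x\to\cO_x[2]$. Its cone has exactly two non-zero cohomology sheaves, both simple, and $f$ is up to sign and shift the connecting morphism of its truncation triangle. So the cone is indecomposable. Its class is zero, and Lemma \ref{lem:weight}(1) excludes a universal AR-triangle.

If $X$ is a curve, every indecomposable object is a shift of a sheaf. Choose $\lambda\in\kk\setminus\mathbb Q$ and put $v:=\chi(\cO_X,-)+\lambda\chi(\cO_x,-)$. For a non-zero sheaf $F$ we have $v[F]=\chi(X,F)-\lambda\rank F$. This is irrational if $\rank F>0$, and it is a positive integer otherwise. So Lemma \ref{lem:weight}(2) applies. If $X$ is a point, take $v=\chi(\cO_X,-)$.
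\end{proof}

\begin{remark}
It is remarked in \cite[Section 4.2]{Minamoto} that a regular weight exists once $\kk$ has sufficiently large degree over its prime field. That remark needs the additional hypothesis that no root vanishes in $K_0(A)\otimes\kk$. The hypothesis fails for the Beilinson algebra of $\mathbb P^2$ by the proof above. By Theorem \ref{thm:gabriel}, it fails in positive characteristic for every smooth and proper dg-algebra that is not of Dynkin type.
\end{remark}

\appendix
\section{The theorems of Kleiner and Hanihara}\label{sec:appendix}

Let $P$ be a finite poset. A \emph{matrix representation} of $P$ of dimension $d=(d_0,(d_y)_{y\in P})$ is a matrix over $\kk$ with $d_0$ rows, whose columns are divided into blocks of sizes $d_y$. Two representations are \emph{equivalent} if one is obtained from the other by the following operations: invertible row operations, invertible column operations within a block, and the addition of a multiple of a column in block $y'$ to a column in block $y$ whenever $y'\prec y$. Direct sums are formed block by block.

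\begin{theorem}[{\cite{Kleiner}; see \cite{Ringel,Simson}}]\label{thm:kleiner}
If $P$ has infinitely many inequivalent indecomposable representations, then there is a vector $\mu$ such that $n\mu$ is the dimension of an indecomposable representation for every $n\geq1$.
\end{theorem}

Indeed, by Kleiner's criterion $P$ then contains one of the five critical posets $(1,1,1,1)$, $(2,2,2)$, $(1,3,3)$, $(1,2,5)$ and $(N,4)$ as a full subposet. One takes for $\mu$ the minimal positive radical vector of the quadratic form of this subposet, extended by zero. Any of its homogeneous tubes supplies the required representations.

\begin{theorem}[{\cite{Hanihara}}]\label{thm:hanihara}
Let $\cT$ be an algebraic triangulated category satisfying our standing conventions. If $\cT$ has finitely many indecomposable objects up to isomorphism and shift, then it is triangle equivalent to $\Db(\md\kk Q)$ for a disjoint union $Q$ of Dynkin quivers of types $A$, $D$ and $E$.
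\end{theorem}

\end{document}
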